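\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Dimension of Fatou sets of $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $1<p\leq\infty$, $p\neq2$ and $n\geq2$. In the half-space, and in every bounded Lipschitz domain in $\R^n$, we construct a bounded $p$-harmonic function that has nontangential limits only on a set of Hausdorff dimension strictly less than $n-1$. We also construct a bounded positive $p$-harmonic function that vanishes on the boundary outside a compact set of such a dimension. In the half-space, for $p\geq3$, there are examples with exceptional sets of dimension at most
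$$
n-1-c\min\{p,n\},
$$
where $c>0$ is an absolute constant.
\end{abstract}

\noindent Keywords: Fatou's theorem, Hausdorff dimension, $p$-harmonic measure, The $p$-Laplace equation

\noindent\textit{2020 Mathematics Subject Classification: 35J92, 31B25, 31C45, 28A78}

\section{Introduction}
By Fatou's theorem, a bounded harmonic function in a ball or a half-space has a nontangential limit at almost every boundary point. This paper is about how much of that remains true for $p$-harmonic functions, the solutions of
$$
\Delta_pu:=\nabla\cdot(|\nabla u|^{p-2}\nabla u)=0 .
$$
For $p=\infty$ the equation is $\langle D^2u\,\nabla u,\nabla u\rangle=0$, in the viscosity sense.

We let $n\geq2$ and take $\Omega\subset\R^n$ to be either a bounded Lipschitz domain with Lipschitz constant $M$, or the half-space $\HH=\{x_n>0\}$, in which case $M=0$. Put $d(x)=\dist(x,\R^n\setminus\Omega)$. A curve in $\Omega$ tending to $\xi\in\partial\Omega$ is \emph{nontangential} if $|x-\xi|/d(x)$ is bounded along it. The \emph{Fatou set} of $u$ consists of the boundary points at which $u$ has a limit along at least one such curve.

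For finite $p\neq2$, Wolff \cite{Wol} and Lewis \cite{Lew} found bounded $p$-harmonic functions in the half-plane with radial limits only on a set of length zero. In the other direction, Manfredi and Weitsman \cite{MW} and Fabes, Garofalo, Mar\'in-Malave and Salsa \cite{FGMS} showed that in a smooth domain the Hausdorff dimension of the Fatou set is bounded below by a positive constant. These results from the 1980s leave open whether the dimension is always $n-1$. To the best of our knowledge, this has not been decided for any $p\neq 2$, even in the half-plane.

We show that the answer is negative for every $p\neq2$, in every dimension and in every domain of the above kind.

\begin{Theorem}\label{teo:1}
Let $1<p\leq\infty$ and $p\neq2$. There is $\alpha=\alpha(n,p,M)<n-1$ for which the following statements hold.
\begin{enumerate}
\item There are a $p$-harmonic function $u\colon\Omega\to[0,1]$ and a set $E\subset\partial\Omega$ with $\mathcal H^\alpha(E)=0$ such that
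$$
\liminf u=0\quad\text{and}\quad\limsup u=1
$$
along every nontangential curve tending to a point of $\partial\Omega\setminus E$. In particular, the Fatou set of $u$ has dimension at most $\alpha$.
\item There is a bounded positive $p$-harmonic function in $\Omega$ that tends to zero at every boundary point outside a compact set $K$ with $\mathcal H^\alpha(K)=0$.
\end{enumerate}
For $p\geq3$, the number $\alpha$ can be chosen independent of $p$.
\end{Theorem}

If $\Omega$ is bounded, the $p$-harmonic measure $\omega_p(x,E)$ of $E\subset\partial\Omega$ is the infimum of $v(x)$ over all nonnegative $p$-superharmonic $v$ whose lower limit is at least $1$ at each point of $E$. It too is carried by a set of lower dimension.

\begin{Corollary}\label{cor:1}
Let $\Omega$ be bounded and let $p$ and $\alpha$ be as in Theorem \ref{teo:1}. There is a $\sigma$-compact set $E\subset\partial\Omega$ with $\mathcal H^\alpha(E)=0$ such that
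$$
\omega_p(\cdot,E)\equiv1\quad\text{and}\quad\omega_p(\cdot,\partial\Omega\setminus E)\equiv0.
$$
\end{Corollary}

When both $p$ and $n$ are large, so is the loss of dimension.

\begin{Theorem}\label{teo:2}
There is an absolute constant $c>0$ such that if $\Omega=\HH$ and $3\leq p\leq\infty$, then both statements of Theorem \ref{teo:1} hold with
$$
\alpha=n-1-c\min\{p,n\},
$$
the set $K$ being closed instead of compact.
\end{Theorem}

\begin{Remark}
Two comments on sharpness:
\begin{enumerate}
\item For the set $K$, the order $\min\{p,n\}$ in Theorem \ref{teo:2} is optimal. This is clear if $p\geq n$. If $p<n$, a closed set with $\mathcal H^{n-p}(K)=0$ is removable for bounded $p$-harmonic functions \cite[Chapters 2 and 7]{HKM}. Odd reflection and Liouville's theorem then rule out a function as in (2).
\item We do not find the smallest possible $\alpha$. The gaps $n-1-\alpha$ given by the proofs are far from optimal numerically.
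\end{enumerate}
\end{Remark}

The starting point is an idea of Hynd, Larson and Lindgren \cite{HLL}. They estimate the decay of extremals of Morrey's inequality by using Aronsson's singular planar solutions as barriers in $\R^n$, with an exponent slightly different from the half-plane exponent $\beta_p$. We use such barriers, together with the fact that $\beta_p\neq1$, to build a local modification of supersolutions. It raises the average of the boundary values and changes nothing outside a small ball. The result is again an exact supersolution, so the modification can be repeated along a geometric sequence of scales. That is what lowers the dimension.

\subsection{Known results}
The examples in \cite{Wol} (for $p>2$) and \cite{Lew} (for $p<2$) are gap series built from a periodic solution that violates the mean value property. The idea of accumulating such a defect over many scales, which we also follow, is Wolff's. Llorente, Manfredi and Wu \cite{LMW} used it to prove that $\omega_p$ is not subadditive on null sets in the half-plane. Akman, Lewis and Vogel extended Wolff's theorem to the disc \cite{ALV1} and to further equations and domains with flat boundaries \cite{ALV2}. In \cite{ALV2} the defect is already derived from the homogeneity of a singular solution. All these works give exceptional sets of measure zero, with no bound on their dimension. We are not aware of earlier counterexamples to Fatou's theorem in general Lipschitz domains or for $p=\infty$.

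For the discrete $p$-Laplacian on trees, a loss of dimension was established by Kaufman and Wu \cite{KW}; see also \cite{KLW}.

\subsection{Plan of the paper}
Section \ref{sec:prel} collects notation and standard facts. In Section \ref{sec:block}, separable planar solutions are assembled into one supersolution in $\HH$. Section \ref{sec:drop} inserts copies of it at all scales, and Section \ref{sec:large} gives a more efficient construction for $p\geq n$. The theorems and the corollary are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prel}
From now on $1<p\leq\infty$ and $p\neq2$. We write $x=(x',x_n)$, $B_r=B_r(0)$ and $\Omega_g=\{x_n>g(x')\}$. That $\Omega$ has Lipschitz constant $M$ means that near each boundary point it coincides, in suitable orthonormal coordinates, with $\Omega_g$ for an $M$-Lipschitz $g\colon\R^{n-1}\to\R$. Since $\Omega_g$ is a bi-Lipschitz image of $\HH$, every locally Lipschitz function $w$ in $\Omega_g$ satisfies
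\begin{equation}\label{eq:qc}
|w(x)-w(y)|\leq(1+M)^2\|\nabla w\|_{L^\infty}|x-y|.
\end{equation}

Let $q=1/(p-1)$, with $q=0$ if $p=\infty$. For $v\in C^2$ with $\nabla v\neq0$, set $\nu=\nabla v/|\nabla v|$ and
$$
\LL v=v_{\nu\nu}+q(\Delta v-v_{\nu\nu}),\qquad v_{\nu\nu}=\langle D^2v\,\nu,\nu\rangle .
$$
For finite $p$ we have $\Delta_pv=(p-1)|\nabla v|^{p-2}\LL v$. By a \emph{supersolution} we mean a continuous $p$-superharmonic function, or equivalently a continuous viscosity supersolution. The facts below can be found in \cite{HKM,JLM,Tol84} for $p<\infty$ and in \cite{ACJ,Jen} for $p=\infty$.

\begin{itemize}
\item Being a supersolution is a local property. It is preserved by finite minima, by adding constants, by multiplying by positive constants and by similarities of $\R^n$. Constants are supersolutions, and so are $C^2$ functions with $\nabla v\neq0$ and $\LL v\leq0$.
\item If $u$ is $p$-harmonic and $v$ is a supersolution in an open set, and $\limsup(u-v)\leq0$ at every boundary point (including infinity if the set is unbounded), then $u\leq v$.
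\item $p$-harmonic functions are locally Lipschitz and satisfy Harnack's inequality and the strong maximum principle. Their locally uniform limits are $p$-harmonic.
\item In a bounded Lipschitz domain, the Dirichlet problem with continuous data has a solution that is continuous up to the boundary.
\end{itemize}

For $0\leq f\in C_c(\partial\Omega)$, let $Hf\in C(\overline\Omega)$ be the $p$-harmonic function with boundary values $f$, which we require to vanish at infinity if $\Omega=\HH$. To see that it exists in that case, take the increasing limit $u$ of the solutions in large half-balls with zero data on the curved part. Comparison in a fixed half-ball shows that $u$ attains the values $f$. The odd reflection of $u$ is $p$-harmonic near infinity. If $m=\limsup_{|x|\to\infty}u$, then Harnack's inequality gives $m+\e-u\geq c(m+\e)$ on all large spheres, with $c>0$ independent of $\e>0$. Hence $m=0$.

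\section{Barriers from separable solutions in the plane}\label{sec:block}
For $1<p<\infty$, there is a $p$-harmonic function in the upper half-plane of the form
\begin{equation}\label{eq:A}
A(r\cos\theta,r\sin\theta)=r^{-\beta}F(\theta),
\end{equation}
where $F$ is smooth on $[0,\pi]$, positive in $(0,\pi)$ and zero at the endpoints, and
$$
\beta=\beta_p=\frac{3-p+2\sqrt{p^2-3p+3}}{3(p-1)}>0.
$$
See \cite{Aro} and \cite[Section 3]{HLL} for $p>2$, and \cite{Tol83} and \cite[Section 1]{ALV0} for all $p$. From the identity $(2p-3)^2-(p^2-3p+3)=3(p-1)(p-2)$ we see that $\beta_p>1$ if $p<2$ and $\beta_p<1$ if $p>2$.

We use this function when $p<3$. When $3\leq p\leq\infty$ we take instead $\beta=2/3$ and $F=\sin\theta$ in \eqref{eq:A}; functions of this type appear in \cite{LMTW}. A computation in polar coordinates gives
$$
\LL(r^{-\beta}\sin\theta)=(\beta+1)r^{-\beta-2}\sin\theta\left(\beta-q-\frac{(1-q)(1-\beta)\cos^2\theta}{\cos^2\theta+\beta^2\sin^2\theta}\right).
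$$
For $\beta=2/3$ and $q\leq1/2$, the last factor is at least $(1-2q)/3\geq0$. In all cases, therefore,
\begin{equation}\label{eq:cases}
\beta>1\text{ and }\LL A=0\quad\text{if }p<2,\qquad\qquad\beta<1\text{ and }\LL A\geq0\quad\text{if }p>2.
\end{equation}
By homogeneity, $A(z)\leq C|z|^{-\beta}$ and $|\nabla A(z)|\geq\beta A(z)/|z|$.

\begin{Lemma}\label{lem:block}
There are a Lipschitz function $V$ on $\overline\HH$, which is a supersolution in $\HH$, and a relatively open set $G\subset\overline\HH\cap B_{1/2}$ such that
\begin{enumerate}
\item[(a)] $V=1$ outside $B_{1/2}$,
\item[(b)] $V\leq-1$ on $\overline G\setminus G$,
\item[(c)] the function $W$ equal to $V$ in $G$ and to $\min\{V,0\}$ in $\overline\HH\setminus G$ satisfies
$$
\int_{\R^{n-1}}W(x',0)\,dx'>0.
$$
\end{enumerate}
The same $V$ and $G$ can be used for all $p\geq3$.
\end{Lemma}

Note that, by (a) and (b), $W$ is Lipschitz and vanishes outside $B_{1/2}$.

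\begin{proof}
By dilation, we may replace $B_{1/2}$ with any ball centered at the origin. Multiply $A$ by a constant so that $A\geq3$ on $[-2,2]\times[1,2]$. Then also $A(0,y)\geq3$ for $0<y\leq2$. Fix $\rho>3$ such that $A(z)<1$ for $|z|\geq\rho-2$. Fix exponents $0<\mu<1<m$ such that $m\beta<1$ if $p>2$, and $\mu\beta>1$ if $p<2$.

We regard a function of $z=(s,y)$ as a function of $x\in\overline\HH$ through
$$
s=|x'|-R,\qquad y=x_n,
$$
where $R>\rho+1$ is so large that
\begin{equation}\label{eq:R}
\frac{q(n-2)}{R-\rho-1}\leq\frac{\beta\min\{m-1,1-\mu\}}{\rho+3}.
\end{equation}
Let $\tilde A(z)=A(z+z_0)$, where $z_0$ lies in the open upper half-plane and $|z_0|<2$. Denote the planar operator by $\LL_2$. For $k>0$, we have in $\HH\cap\{|z|<\rho+1\}$
$$
\LL(\tilde A^k)=k\tilde A^{k-1}\left(\LL_2\tilde A+(k-1)\frac{|\nabla\tilde A|^2}{\tilde A}+\frac{q(n-2)}{|x'|}\,\partial_s\tilde A\right),\qquad\frac{|\nabla\tilde A|}{\tilde A}\geq\frac{\beta}{\rho+3}.
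$$
By \eqref{eq:R}, the second term dominates the third in absolute value when $k=m$ or $k=\mu$. In view of \eqref{eq:cases}, $-\tilde A^m$ is a supersolution in this region, and so is $\tilde A^\mu$ if $p<2$.

For $0<\delta<1$, put $A_\pm(z)=A(s\mp1,y+\delta)$ and
$$
V_0=\min\{1,\,2-A_+^m,\,2-A_-^m\},\qquad G=\{|s|<1,\ 0\leq y<1\}.
$$
Then $V_0$ is Lipschitz and equals $1$ for $|z|\geq\rho$. It is thus a supersolution in all of $\HH$. The normalization of $A$ gives $\max\{A_+,A_-\}\geq3$ on the top and the sides of $G$, so $V_0\leq-1$ on $\overline G\setminus G$. It remains to arrange (c). For functions of $s$, the measure $dx'$ is a constant multiple of $(R+s)^{n-2}ds$, and this weight is bounded above and below on $[-\rho,\rho]$.

\emph{The case $p>2$.} Take $V=V_0$. On $\{y=0\}$, the function $W$ vanishes for $|s|\geq\rho$, and
$$
|W-1_{\{|s|<1\}}|\leq A_+^m+A_-^m.
$$
Now $A(s,\delta)^m\leq C|s|^{-m\beta}$, which is locally integrable, and $A(s,\delta)\to0$ as $\delta\to0$ for $s\neq0$. By dominated convergence, $W(\cdot,0)\to1_{\{|s|<1\}}$ in $L^1$. So (c) holds for small $\delta$. If $p\geq3$, we choose $R$ for the value $q=1/2$, and then nothing depends on $p$.

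\emph{The case $p<2$.} Fix $\delta$ so small that $A(\pm1,\delta)<1$. Then $V_0=1$ on $\{|z|\leq a\}$ for some $a\in(0,1)$. For $0<\tau<a$, let
$$
V_1(z)=\e A(s,y+\tau)^\mu,
$$
where $\e>0$ is chosen, independently of $\tau$, so that $V_1<1$ for $|z|\geq a/2$. Define
$$
V=\begin{cases}
V_1&\text{if }|z|\leq a,\\
\min\{V_0,V_1\}&\text{in the rest of }G,\\
V_0&\text{outside }G.
\end{cases}
$$
We have $V_1<V_0$ near $\{|z|=a\}$, and $V_0<0<V_1$ near $\overline G\setminus G$. Hence $V$ is a Lipschitz supersolution satisfying (a) and (b). Moreover,
$$
W\geq\min\{V_0,0\}+V_11_{\{|z|\leq a\}}.
$$
The first term does not depend on $\tau$, while
$$
\int_{-\tau}^{\tau}V_1(s,0)\,ds=\e\,\tau^{1-\mu\beta}\int_{-1}^1A(s,1)^\mu\,ds\to\infty\quad\text{as }\tau\to0.
$$
So (c) holds for small $\tau$.
\end{proof}

\section{A gain at one scale implies a loss of dimension}\label{sec:drop}
All our results will be deduced from the existence of the following barriers. They are small inside the domain, although they are at least $1$ on all but a thin part of the boundary.

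\begin{Definition}\label{def:adm}
A number $\alpha>0$ is \emph{admissible} for $\Omega$ if, for every $\xi\in\partial\Omega$, $r>0$ and $\e\in(0,1)$, there is an open neighborhood $U\subset B_r(\xi)$ of $\xi$ with the following property. For all $h,\eta>0$ there is a positive supersolution $v$ in $\Omega$, continuous on $\overline\Omega$, such that
\begin{enumerate}
\item $v=1$ outside $B_r(\xi)$,
\item $v\leq\e$ in $U\cap\{d\geq h\}$,
\item $\partial\Omega\cap\{v<1\}$ is covered by finitely many balls whose radii satisfy $\sum r_i^\alpha<\eta$.
\end{enumerate}
\end{Definition}

\begin{prop}\label{prop:adm}
There is an admissible $\alpha=\alpha(n,p,M)<n-1$. For $p\geq3$ it can be chosen independent of $p$.
\end{prop}

The proposition comes from iterating the next lemma. We write $\Gamma(x')=(x',g(x'))$.

\begin{Lemma}\label{lem:step}
There are $L,\sigma,\gamma>0$ and an integer $T\geq2$, depending only on $n$, $M$ and the pair $V,G$ of Lemma \ref{lem:block}, with the following property. Let $g$ be $M$-Lipschitz, and let $P\subset\R^{n-1}$ be a finite union of closed cubes of side $\ell$ with disjoint interiors. Let $v$ be a positive supersolution in $\Omega_g$ such that $\log v$ is Lipschitz and $|\nabla\log v|\leq L/\ell$. Then there is a positive supersolution $v^*$ in $\Omega_g$ such that
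\begin{enumerate}
\item[(i)] $\log v^*$ is Lipschitz and $|\nabla\log v^*|\leq LT/\ell$,
\item[(ii)] $v^*(x)=v(x)$ if $x'\notin P$ or $\dist(x,\Gamma(P))\geq\ell$,
\item[(iii)] $\displaystyle\int_P(v^*\circ\Gamma)^{-\sigma}dx'\leq e^{-\gamma}\int_P(v\circ\Gamma)^{-\sigma}dx'$.
\end{enumerate}
\end{Lemma}

Let us carry out the iteration before proving the lemma.

\begin{proof}[Proof of Proposition \ref{prop:adm}]
Fix $\alpha\in(0,n-1)$ with $n-1-\alpha<\gamma/\log T$, and let $\xi$, $r$ and $\e$ be given. We may assume that $\xi=0$ and, after decreasing $r$, that $\Omega\cap B_{2r}=\Omega_g\cap B_{2r}$. Put $\rho=r/(4+4M)$.

Take $\chi\in C_c(\partial\Omega)$ with $0\leq\chi\leq1$ that equals $1$ at the origin and nowhere else. By the strong maximum principle, the supersolution
$$
b=\min\{1,\,\e/2+C(1-H\chi)\}
$$
equals $1$ outside $B_{\rho/2}$ if $C$ is large. We may therefore regard it as a supersolution in $\Omega_g$, where it is locally Lipschitz. For small $\tau>0$, the function $v_0=b(\cdot+\tau e_n)$ is a Lipschitz supersolution in $\Omega_g$ with
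\begin{equation}\label{eq:v0}
\e/2\leq v_0\leq1,\qquad v_0=1\text{ outside }B_\rho,\qquad v_0<\e\text{ in }U\cap\overline\Omega,
\end{equation}
where $U\subset B_r$ is a small ball centered at the origin.

Now let $h,\eta>0$. Choose $0<\ell_0\leq\min\{h,\rho/\sqrt n\}$ with $|\nabla\log v_0|\leq L/\ell_0$. Let $P$ be the union of those cubes in a grid of side $\ell_0$ that meet $\{|x'|\leq\rho\}$. Then $\Gamma(P)\subset\partial\Omega\cap\overline B_{r/2}$. Set $\ell_j=T^{-j}\ell_0$, and let $v_{j+1}=v_j^*$ be obtained from Lemma \ref{lem:step}, with $P$ subdivided into cubes of side $\ell_j$. By (i), this can be repeated indefinitely.

By (ii), $v_N=1$ outside $B_{3r/4}$, so we may regard $v_N$ as a supersolution in $\Omega$. Also $v_N=v_0$ in $U\cap\{d\geq h\}$. This gives (1) and (2) in Definition \ref{def:adm}.

Any boundary point where $v_N<1$ belongs to $\Gamma(P)$. Let $k_N$ be the number of cubes $Q\subset P$ of side $\ell_N$ such that $\Gamma(Q)$ contains such a point. On these cubes $v_N\circ\Gamma\leq C$, by (i) and \eqref{eq:qc}. Therefore (iii) yields
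$$
k_N\ell_N^{n-1}\leq C\int_P(v_N\circ\Gamma)^{-\sigma}dx'\leq Ce^{-\gamma N},
$$
with constants independent of $N$. Each $\Gamma(Q)$ lies in a ball of radius $C\ell_N$, and
$$
k_N\ell_N^\alpha\leq Ce^{-\gamma N}T^{N(n-1-\alpha)}\to0\quad\text{as }N\to\infty.
$$
Thus $v=v_N$ satisfies (3) when $N$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
By Lemma \ref{lem:block}(c), we can fix $t\in(0,1/2)$ so small that $1+tV\geq1/2$ and
$$
I:=\int_{\R^{n-1}}\log(1+tW(x',0))\,dx'>0.
$$
Put $\Phi=\log(1+tV)$ and $\varphi=\log(1+tW)$. Then $\varphi=\Phi$ in $G$, $\varphi=\min\{\Phi,0\}$ outside $G$, and $\varphi=0$ outside $B_{1/2}$. Let $C_0\geq1$ bound $|\Phi|$, $|\varphi|$ and the Lipschitz constants of both functions. Fix $\eta\in(0,1/2)$ with $2^{n-1}C_0\eta\leq I/(2+2M)$.

\emph{Step 1: a flat piece above each cube.} There is $r_0=r_0(n,M,\eta)>0$ such that the interior of each cube $Q$ of side $\ell$ contains a closed ball $B'\subset\R^{n-1}$, with center $x_Q'$ and radius $r\geq r_0\ell$, on which
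\begin{equation}\label{eq:flat}
\lambda\leq g\leq\lambda+\eta r
\end{equation}
for some affine function $\lambda$ with $|\nabla\lambda|\leq M$. This is well known (cf.\ \cite{BJLPS}), and the proof is short. We may assume that $Q=[0,1]^{n-1}$ and $g(0)=0$, so that $g$ ranges over a compact subset of $C(Q)$. At an interior point where $g$ is differentiable, we find $B'$ and an affine $\lambda_0$ with $|\nabla\lambda_0|\leq M$ and $|g-\lambda_0|\leq\eta r/4$ on $B'$. Then \eqref{eq:flat} holds with $\lambda=\lambda_0-\eta r/2$ for all functions within distance $\eta r/4$ of $g$. A finite subcover gives $r_0$.

Let $B_Q\subset\R^n$ be the ball with center $(x_Q',\lambda(x_Q'))$ and radius $r$. It contains $\Gamma(x_Q')$ and has diameter less than $\ell$. Balls belonging to different cubes have disjoint closures. Let $S$ be a similarity mapping $B_Q$ onto $B_1$ and $\{x_n>\lambda(x')\}$ onto $\HH$. By \eqref{eq:flat}, $S$ maps $B_Q\cap\Omega_g$ into $\HH$. Set $\varphi_Q=\varphi\circ S$ in $B_Q\cap\overline{\Omega_g}$ and $\varphi_Q=0$ elsewhere. We have
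$$
\int_{B'}\varphi(S(x',\lambda(x')))\,dx'=\frac{r^{n-1}I}{\sqrt{1+|\nabla\lambda|^2}}\geq\frac{r^{n-1}I}{1+M}.
$$
Replacing $\lambda$ by $g$ changes the integrand by at most $C_0\eta$. By the choice of $\eta$,
\begin{equation}\label{eq:gain}
\int_Q\varphi_Q\circ\Gamma\,dx'\geq c_0|Q|,\qquad c_0:=\frac{r_0^{n-1}I}{2+2M}.
\end{equation}
In particular, $c_0\leq C_0$.

\emph{Step 2: the modification.} Fix $0<\kappa<\min\{\log(1+t),c_0/4\}$ and write $w=\log v$. By \eqref{eq:qc}, we can fix $L$ so small that the hypothesis $|\nabla w|\leq L/\ell$ makes the oscillation of $w$ at most $\kappa$, both on $B_Q\cap\overline{\Omega_g}$ and on $\Gamma(Q)$. For each cube $Q$ of $P$, let $a=w(\Gamma(x_Q'))$ and define, for $x\in B_Q\cap\overline{\Omega_g}$,
$$
w^*(x)=\begin{cases}
a+\Phi(Sx)&\text{if }Sx\in G,\\
\min\{w(x),\,a+\Phi(Sx)\}&\text{if }Sx\notin G.
\end{cases}
$$
Outside these balls let $w^*=w$. Put $v^*=e^{w^*}$.

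Near $\partial B_Q$ we have $a+\Phi\circ S=a+\log(1+t)>w$, and so $w^*=w$. If $Sx\in\overline G\setminus G$, then
$$
a+\Phi(Sx)\leq a+\log(1-t)<a-\kappa\leq w(x),
$$
and so $w^*=a+\Phi\circ S$ near $x$. Consequently, near every point $v^*$ coincides with $v$, with $e^a(1+tV\circ S)$, or with the minimum of the two. It is therefore a supersolution, and
$$
|\nabla w^*|\leq\max\{L,\,C_0/r_0\}/\ell.
$$
This gives (i) for any integer $T\geq\max\{2,C_0/(r_0L)\}$. Property (ii) holds by construction.

\emph{Step 3: the integral estimate.} By the definition of $w^*$, the function $X=(w^*-w)\circ\Gamma$ differs from $\varphi_Q\circ\Gamma$ by at most $\kappa$ on $Q$. Hence $|X|\leq2C_0$, and by \eqref{eq:gain} the average of $X$ over $Q$ is at least $3c_0/4$. Let $\sigma=c_0/(16C_0^2)$. Since $e^{-y}\leq1-y+y^2$ for $|y|\leq1$,
$$
\frac1{|Q|}\int_Qe^{-\sigma X}dx'\leq1-\frac34\sigma c_0+4\sigma^2C_0^2\leq e^{-\sigma c_0/2}.
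$$
The oscillation of $w\circ\Gamma$ on $Q$ is at most $c_0/4$, so
$$
\int_Qe^{-\sigma w^*\circ\Gamma}dx'\leq e^{-\sigma c_0/2}|Q|\max_Qe^{-\sigma w\circ\Gamma}\leq e^{-\sigma c_0/4}\int_Qe^{-\sigma w\circ\Gamma}dx'.
$$
Summing over the cubes gives (iii) with $\gamma=\sigma c_0/4$.
\end{proof}

\section{Large exponents give a large loss}\label{sec:large}
For $p\geq n$ there is a barrier with a point singularity whose shape does not depend on the dimension. We let overlapping copies of it cover a horizontal hyperplane, and raise the supersolution below that hyperplane. The copies touch only a fraction of the boundary that is exponentially small in $n$. The counting at the end of the proof is of the kind used for mean porous sets, cf.\ \cite{KR}.

\begin{prop}\label{prop:large}
There are absolute constants $n_0$ and $c_1\in(0,1)$ such that $(1-c_1)(n-1)$ is admissible for $\HH$ whenever $n_0\leq n\leq p\leq\infty$.
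\end{prop}

\begin{proof}
The function $A_*(x)=x_n/|x|^2$ satisfies, in $\HH$,
$$
|\nabla A_*|=|x|^{-2},\qquad\LL A_*=2\bigl(1-q(n-1)\bigr)A_*|x|^{-2}\geq0.
$$
Let $\delta=1/640$ and $t=\delta/20$, and define on $\overline\HH$
$$
\Theta(x)=1+t\bigl(2-10A_*(x+\delta e_n)\bigr),\qquad D=\{\Theta<1+t\}=\overline\HH\cap B_5((5-\delta)e_n).
$$
Then $\Theta\geq1/2$ is a supersolution, and $\log\Theta$ is Lipschitz with an absolute constant $C_1$. One checks directly that
\begin{enumerate}
\item[(a)] $D\subset B_{10}$, and $\Theta=1+t$ on $\overline D\setminus D$,
\item[(b)] $\Theta(x',1)\leq1-2t$ if $|x'|\leq1$,
\item[(c)] $\dist((x',0),D)>1/500$ if $|x'|\geq1/5$.
\end{enumerate}
Fix the absolute constants $\kappa=t/2$, $L=\kappa/100$ and $T=\max\{12000,C_1/L\}$.

Given $\xi=0$, $r$ and $\e$, take $v_0$ and $U$ as in \eqref{eq:v0}, where now $\rho=r/4$. Given $h$, choose $0<\ell_0\leq\min\{h/10,r/48\}$ with $|\nabla\log v_0|\leq L/\ell_0$. Let $\ell_j=T^{-j}\ell_0$, and let $\mathcal N_j$ be a maximal $\ell_j$-separated subset of $\partial\HH$.

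\emph{Step 1: the iteration.} Suppose that $0<v_j\leq1$ is a supersolution, that $w_j=\log v_j$ is $L/\ell_j$-Lipschitz, and that $O_j=\{x\in\overline\HH:v_j(x)<1\}$ is bounded. Call $z\in\mathcal N_j$ active if $\dist(z,O_j)<2\ell_j$, and put $D_z=z+\ell_jD$. Let $\lambda(x)=e^\kappa$ for $x_n<\ell_j$ and $\lambda(x)=1$ otherwise. Define $v_{j+1}(x)$ as the smallest of the numbers
$$
1,\qquad\lambda(x)v_j(x),\qquad\Theta_z(x):=v_j(z)\,\Theta\Bigl(\frac{x-z}{\ell_j}\Bigr)\quad(z\text{ active},\ x\in D_z).
$$

If $x\in\overline{D_z}\setminus D_z$, then (a) gives
$$
\log\Theta_z(x)\geq w_j(x)-10L+\log(1+t)>w_j(x)+\kappa,
$$
so the term $\Theta_z$ can be omitted near $x$. Next let $x_n=\ell_j$. If $x\notin\overline{O_j}$, then $\lambda v_j\geq1$ near $x$. If $x\in\overline{O_j}$, pick $z\in\mathcal N_j$ with $|x'-z'|\leq\ell_j$. This point is active, and by (b) we have $x\in D_z$ and
$$
\log\Theta_z(x)\leq w_j(x)+2L-2t<w_j(x).
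$$
In both cases the term $\lambda v_j$ can be omitted near $x$.

Thus $v_{j+1}$ is locally a minimum of finitely many supersolutions, and $w_{j+1}$ is $L/\ell_{j+1}$-Lipschitz. Moreover, $v_{j+1}=v_j$ for $x_n\geq10\ell_j$, and every point of $O_{j+1}$ is within distance $12\ell_j$ of $O_j$. The construction can therefore be repeated, and
\begin{equation}\label{eq:chain}
\dist(x,O_j)<24\ell_j\quad\text{for }x\in O_N\text{ and }0\leq j\leq N.
\end{equation}
In particular, each $v_N$ satisfies (1) and (2) in Definition \ref{def:adm}.

\emph{Step 2: the exceptional points.} Let $x\in O_N\cap\partial\HH$ and
$$
J(x)=\{0\leq j<N:\dist(x,\mathcal N_j)<\ell_j/5\}.
$$
By \eqref{eq:chain}, there are points $y_j\in O_j$ with $|y_j-x|<24\ell_j$ and $y_N=x$. They satisfy $w_j(y_{j+1})\geq w_j(y_j)-48L$. Since $w_{j+1}\geq w_j-10L-\log2$ everywhere, we always have
$$
w_{j+1}(y_{j+1})\geq w_j(y_j)-1.
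$$
Suppose that $j\notin J(x)$. As $|y_{j+1}-x|<\ell_j/500$, property (c) shows that $y_{j+1}$ lies in no $D_z$ with $z\in\mathcal N_j$. Also $\lambda(y_{j+1})=e^\kappa$ and $v_{j+1}(y_{j+1})<1$. Therefore
$$
w_{j+1}(y_{j+1})=\kappa+w_j(y_{j+1})\geq w_j(y_j)+\kappa/2.
$$
Adding these inequalities, we obtain
$$
0>w_N(x)\geq\log(\e/2)+\frac\kappa2\bigl(N-\#J(x)\bigr)-\#J(x).
$$
Hence $\#J(x)\geq\kappa N/4$ once $N$ is large, depending only on $\e$.

\emph{Step 3: counting.} Fix $J\subset\{0,\dots,N-1\}$ such that $Y=\{x\in O_N\cap\partial\HH:J(x)=J\}$ is not empty. Let $Y_j$ be the open $\ell_j$-neighborhood of $Y$ in $\partial\HH=\R^{n-1}$. These sets decrease in $j$. If $j\in J$, then $Y_{j+1}$ is covered by the balls of radius $\ell_j/4$ centered at those $z\in\mathcal N_j$ with $\dist(z,Y)<\ell_j/5$. The concentric balls of twice the radius are disjoint and contained in $Y_j$. Hence $|Y_{j+1}|\leq2^{-(n-1)}|Y_j|$ for $j\in J$, and
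$$
|Y_N|\leq C\,2^{-(n-1)\kappa N/4},
$$
with $C$ independent of $N$ and $J$. Taking a maximal $2\ell_N$-separated subset of $Y$, we cover $Y$ by at most $C|Y_N|\ell_N^{1-n}$ balls of radius $2\ell_N$. There are at most $2^N$ sets $J$. For $\alpha=(1-c_1)(n-1)$, we have thus covered $O_N\cap\partial\HH$ by finitely many balls with
$$
\sum r_i^\alpha\leq C\Bigl(2^{1-(n-1)\kappa/4}\,T^{c_1(n-1)}\Bigr)^N.
$$
This tends to zero if $n-1\geq8/\kappa$ and $T^{c_1}<2^{\kappa/8}$, which proves (3) in Definition \ref{def:adm}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
The barriers allow us to change boundary data at will outside a thin set, while hardly affecting the solution in the interior. Let $\mathcal C$ be the set of $f\in C_c(\partial\Omega)$ with $0\leq f\leq1$.

\begin{prop}\label{prop:change}
Let $\alpha$ be admissible for $\Omega$, let $f,\tilde f\in\mathcal C$ and let $\e\in(0,1)$. There is $f^*\in\mathcal C$, lying pointwise between $f$ and $\tilde f$, such that
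\begin{enumerate}
\item $f^*=\tilde f$ outside a finite union of balls with $\sum r_i^\alpha<\e$,
\item $|Hf^*-Hf|\leq\e$ in $\{d\geq\e\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\e'=\e/3$. Since $Hf$ is uniformly continuous, there is $r>0$ such that its oscillation on $\overline\Omega\cap B_r(\xi)$ is at most $\e'$ for all $\xi\in\partial\Omega$. The set
$$
Z=\{x\in\overline\Omega:H(\max\{f,\tilde f\})(x)\geq\e'\}
$$
is compact. Cover $Z\cap\partial\Omega$ by finitely many neighborhoods $U_i\subset B_r(\xi_i)$, given by Definition \ref{def:adm} for $r$ and $\e'$. Choose $h\in(0,\e)$ so small that they cover $Z\cap\{d\leq h\}$.

For this $h$, take the corresponding supersolutions $v_i$. If $\eta$ is small, all the sets $\partial\Omega\cap\{v_i<1\}$ are covered by one finite family of balls with $\sum(2r_k)^\alpha<\e$. Let $\zeta\colon\R^n\to[0,1]$ be continuous, equal to $1$ on these balls and equal to $0$ outside their doubles. Then
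$$
f^*=\zeta f+(1-\zeta)\tilde f
$$
satisfies (1).

On $\partial\Omega$ we have $|f^*-f(\xi_i)|\leq\e'+v_i$. This is trivial where $v_i\geq1$, and any other boundary point lies in $B_r(\xi_i)$ and satisfies $f^*=f$. Comparison, applied to $Hf^*$ and to $-Hf^*$, gives
$$
|Hf^*-f(\xi_i)|\leq\e'+v_i\quad\text{in }\Omega.
$$
It follows that $|Hf^*-Hf|\leq3\e'$ on $U_i\cap\{d=h\}$. Outside $Z$, both $Hf^*$ and $Hf$ take values in $[0,\e']$. Thus $|Hf^*-Hf|\leq\e$ on all of $\{d=h\}$, and comparison in $\{d>h\}$ yields (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:1}]
We show that both statements hold for every admissible $\alpha$. By Proposition \ref{prop:adm}, this is enough.

(1) For odd $k$ let $\tilde f_k=0$, and for even $k$ let $\tilde f_k\in\mathcal C$ equal $1$ on $\partial\Omega\cap B_k$. Start with $f_0=0$ and $\e_1=1/2$. Given $f_{k-1}$ and $\e_k$, apply Proposition \ref{prop:change} to $f_{k-1}$, $\tilde f_k$ and $\e_k$. Call the resulting function $f_k$ and the union of balls $E_k$, and put $u_k=Hf_k$. Choose $\rho_k\in(0,2^{-k})$ such that
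$$
|u_k(x)-u_k(y)|\leq2^{-k}\quad\text{for }x,y\in\overline\Omega,\ |x-y|\leq\rho_k,
$$
and set $\e_{k+1}=\min\{\e_k/2,\rho_k/k\}$.

The functions $u_k$ converge locally uniformly to a $p$-harmonic function $u\colon\Omega\to[0,1]$, and
$$
|u-u_k|\leq\sum_{j>k}\e_j\leq2^{-k}\quad\text{in }\{d\geq\rho_k/k\}.
$$
Let $E$ be the set of boundary points lying in infinitely many $E_k$. Since $\sum\e_k<\infty$, we have $\mathcal H^\alpha(E)=0$.

Consider a nontangential curve tending to $\xi\in\partial\Omega\setminus E$. For all large $k$, it contains a point $y_k$ with $|y_k-\xi|=\rho_k$ and $d(y_k)\geq\rho_k/k$. Therefore
$$
|u(y_k)-f_k(\xi)|\leq2^{1-k}.
$$
For large $k$, the value $f_k(\xi)=\tilde f_k(\xi)$ is alternately $0$ and $1$. This proves (1).

(2) Take $f_0\in\mathcal C$ not identically zero, and $\e\in(0,1)$. Let $f_k$ be given by Proposition \ref{prop:change} applied to $f_{k-1}$, $0$ and $2^{-k}\e$. Then $0\leq f_k\leq f_{k-1}$, so the functions $Hf_k$ decrease, locally uniformly, to a $p$-harmonic function $u\geq0$ with
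\begin{equation}\label{eq:lower}
u\geq Hf_0-\e\quad\text{in }\{d\geq\e\}.
\end{equation}
For small $\e$ we get $u\not\equiv0$, and hence $u>0$. The compact set $K=\bigcap_k\supp f_k$ is covered, for each $k\geq1$, by closed balls with $\sum r_i^\alpha<2^{-k}$. So $\mathcal H^\alpha(K)=0$. If $\xi\in\partial\Omega\setminus K$, then $f_k(\xi)=0$ for some $k$, and $0\leq u\leq Hf_k$ shows that $u$ tends to zero at $\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
Carry out the last construction with $f_0=1$ and $\e=1/j$, for $j\geq2$. This gives functions $u_j$ and compact sets $K_j$, and $u_j\to1$ in $\Omega$ by \eqref{eq:lower}. Let $E=\bigcup_jK_j$. The function $1-u_j$ is nonnegative and tends to $1$ at each point of $\partial\Omega\setminus E$, so $\omega_p(\cdot,\partial\Omega\setminus E)\leq1-u_j$. By comparison, $u_j\leq\omega_p(\cdot,E)\leq1$. Now let $j\to\infty$.
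\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:2}]
Suppose that $2\leq k\leq n$ and that $k-1-b$ is admissible for the half-space in $\R^k$. Take the two functions constructed there in the proof of Theorem \ref{teo:1}, and extend them to $\HH$ as functions independent of the other $n-k$ horizontal variables. They remain $p$-harmonic, and nontangential curves project to nontangential curves. The exceptional sets become $E\times\R^{n-k}$ and $K\times\R^{n-k}$, which are null for $\mathcal H^{n-1-b}$. Hence both statements hold in $\HH$ with $\alpha=n-1-b$.

Let $m$ be the integer part of $\min\{p,n\}$. If $m\geq n_0$, take $k=m$. By Proposition \ref{prop:large}, we may use
$$
b=c_1(m-1)\geq\frac{c_1}{3}\min\{p,n\}.
$$
If $m<n_0$, take $k=2$. Since $p\geq3$, Proposition \ref{prop:adm} allows $b=b_0$ for an absolute constant $b_0>0$, and $\min\{p,n\}\leq n_0+1$. The theorem follows with $c=\min\{c_1/3,\,b_0/(n_0+1)\}$.
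\end{proof}

\end{document}
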